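\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[textwidth=14.5cm]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\dS}{\mathrm{dS}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Holonomy groups of projectively flat three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which irreducible, Zariski connected subgroups of $SL(4,\R)$ are holonomy groups of flat projective structures on closed $3$-manifolds. Every finitely generated one, discrete or not, occurs on a circle bundle over a surface, unless it preserves a definite or a Lorentzian quadratic form. Among the remaining groups, only those of closed hyperbolic manifolds occur.
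\end{abstract}

\section{Introduction}
A flat projective structure on a connected $n$-manifold $M$ is a maximal atlas of charts into $\R P^n$ with projective coordinate changes. Let $S^n=(\R^{n+1}\setminus\{0\})/\R_{>0}$. Continuation of a chart gives a local diffeomorphism $D:\tM\to S^n$, equivariant under a homomorphism $\rho:\pi_1(M)\to SL^{\pm}(n+1,\R)$. The image of $\rho$ is the \emph{holonomy group}.

H.~Kato's castling transformations \cite{hkato} were motivated by the classification of projectively flat manifolds. They turn one such manifold into infinitely many, and they keep its holonomy up to passing to the contragredient. This leads to the question of which groups occur as holonomy groups of closed manifolds in the first place.

For surfaces much is known. Choi and Goldman \cite{choi-goldman} classified the real projective structures. Gallo, Kapovich and Marden \cite{gkm} showed that every non-elementary representation of a closed orientable surface group into $SL(2,\C)$ comes from a complex projective structure. In higher dimensions there are classifications for special holonomy, for instance cyclic holonomy \cite{benoist-tores,choi}, and there are non-existence results such as \cite{cooper-goldman}. The main general existence theorem, due to Guichard and Wienhard \cite{gw1,gw2}, concerns Anosov subgroups, which are discrete and word hyperbolic. For Hitchin subgroups of $SL(4,\R)$ it produces circle bundles over surfaces.

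We answer the question for irreducible, Zariski connected groups in dimension three. A linear group is \emph{Zariski connected} if its Zariski closure has no proper algebraic subgroup of finite index. Every linear group has such a subgroup of finite index.

\begin{thm}\label{main}
Let $\Gamma\subset SL(4,\R)$ be finitely generated, Zariski connected and irreducible on $\R^4$. Then $\Gamma$ is the holonomy group of a flat projective structure on a closed $3$-manifold $M$ if and only if one of the following holds:
\begin{enumerate}
\item[\rm(a)] $\Gamma$ preserves no quadratic form of signature $(4,0)$ or $(3,1)$;
\item[\rm(b)] $\Gamma$ is conjugate to a torsion-free cocompact lattice of $SO_0(3,1)$.
\end{enumerate}
In case {\rm(a)} one can take for $M$ a circle bundle over a closed surface. In case {\rm(b)} the only possibility is the hyperbolic manifold $\Gamma\backslash H^3$.
\end{thm}

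The group itself is realized, and not merely a subgroup or an overgroup. For example $SL(4,\Z)$, and every finitely generated dense subgroup of $SL(4,\R)$, is the holonomy group of a closed $3$-manifold. The exceptional behaviour of Lorentzian groups holds in all dimensions $n\geq3$.

\begin{thm}\label{lorentz}
Let $M$ be a closed connected manifold of dimension $n\geq3$ with a flat projective structure whose holonomy group lies in $O(n,1)$. Then $M$ is projectively isomorphic to $S^n$, to $\R P^n$, to a closed hyperbolic manifold, or to the quotient of $(\R^{n-1}\times\R)\setminus\{0\}$ by a map
\[(y,z)\mapsto(\lambda Ry,\lambda^2z),\qquad 0<\lambda<1,\quad R\in O(n-1).\]
\end{thm}

Thus the grafted structures with Fuchsian holonomy studied by Goldman \cite{goldman} have no analogue in higher dimensions.

The existence proof glues tubes around projective lines. This operation comes from the Schottky groups of Nori \cite{nori} and from the work of Ma.~Kato on complex $3$-folds \cite{makato}. We perform it on different sheets of a covering, so that the tubes need not have disjoint images in $S^3$. This is what removes discreteness. The proof of Theorem \ref{lorentz} adapts the convexity method of Carri\`ere \cite{carriere} and Klingler \cite{klingler} to structures whose developing map may cross the light cone. Related results on de Sitter manifolds are due to Mess \cite{mess} and Scannell \cite{scannell}.

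Theorem \ref{main} classifies groups. It does not decide which representations of a given $3$-manifold group occur, and we do not treat reducible groups or existence in dimensions $n\geq4$.

In \S2 we fix notation and prove two facts on linear groups. The circle bundles are constructed in \S3. In \S4 we study developing maps with Lorentzian holonomy. Both theorems are proved in \S5, and \S6 contains examples.

\section{Preliminaries}
{\bf 2.1 \ Convex sets and lifts}

\medskip\noindent
We write $[v]\in S^n$ for the ray through $v$, and $S(E)$ for the great sphere of a subspace $E$. An open hemisphere is an affine space. A subset of $S^n$ is \emph{convex} if it is a convex subset of some open hemisphere. Segments and triangles are always convex in this sense.

A connected set $C\subset S^n$ \emph{lifts through} $x\in\tM$ if $D$ has a continuous section over $C$ passing through $x$. Such a section is unique. If a segment lifts through $x$, so do all nearby segments with the same initial point $D(x)$, and their lifts vary continuously.

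We use the following two theorems.
\begin{itemize}
\item (Benoist \cite{benoist-cone}.) For a Zariski dense subgroup of a connected linear semisimple real Lie group, the closed cone spanned by the Jordan projections of its elements has non-empty interior in the Cartan subspace $\mathfrak a$.
\item (Fried \cite{fried}.) The developing image of a closed connected similarity manifold of dimension $m\geq2$ is $\R^m$ or the complement of a point.
\end{itemize}

\noindent{\bf 2.2 \ Irreducible subgroups of $SL(4,\R)$}

\medskip\noindent
Let $\Gamma$ be as in Theorem \ref{main}. By Zariski connectedness, any two non-empty Zariski open subsets of $\Gamma$ meet. We say that an element has a \emph{middle gap} if the moduli $\lambda_1\geq\dots\geq\lambda_4$ of its eigenvalues satisfy $\lambda_2>\lambda_3$.

\begin{lem}\label{gap}
If $\Gamma$ satisfies {\rm(a)}, then some element of $\Gamma$ has a middle gap.
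\end{lem}
\begin{proof}
Let $H$ be the Zariski closure of $\Gamma$. Its Lie algebra $\mathfrak h$ is irreducible on $\R^4$, hence reductive. The centre of $H$ consists of elements of determinant one in a division algebra, so it is compact. By (a), $H$ is not compact, so $\mathfrak a\neq0$.

Suppose no element has a middle gap. Apply Benoist's theorem in the adjoint group, to a finite index subgroup of $\Gamma$. It shows that the two middle eigenvalues of $X$ agree for all $X$ in an open subset of $\mathfrak a$. Choose such an $X$ on which distinct restricted weights take distinct values. Then one weight $\mu$ accounts for both middle eigenvalues.

The weights which are largest and smallest on $X$ are distinct and conjugate under the Weyl group, so they have equal multiplicities. The multiplicities must therefore be $1,2,1$. Hence $\mu$ is fixed by the Weyl group, so $\mu=0$, and the other two weights are opposite. In particular $\dim\mathfrak a=1$.

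Thus $\mathfrak h$ has a single non-compact simple ideal $\mathfrak s$, of real rank one, and $\R^4$ is an isotypic $\mathfrak s$-module. The only such algebras acting faithfully in dimension four are $\mathfrak{sl}(2,\R)$ and $\mathfrak{sl}(2,\C)$. The possible modules are $S^3\R^2$ and $\R^2\oplus\R^2$ for the first, and $\C^2$ and $\R^{3,1}$ for the second. Only $\R^{3,1}$ has a zero weight. It is absolutely irreducible, so $\mathfrak h=\mathfrak{so}(3,1)$. By Zariski connectedness $\Gamma$ preserves the Lorentzian form, contrary to (a).
\end{proof}

\begin{lem}\label{skew}
For each $2$-plane $E\subset\R^4$, the Zariski open set $U_E=\{s\in\Gamma\mid sE\cap E=0\}$ is non-empty and contains a finite generating set of $\Gamma$.
\end{lem}
\begin{proof}
Suppose $U_E$ is empty, so that any two planes of the orbit $\Gamma E$ intersect non-trivially. By irreducibility the orbit contains distinct planes $P,Q$. Every plane of the orbit contains the line $P\cap Q$ or lies in $P+Q$. A plane with only the first property is transverse to a plane with only the second. Hence one of the two properties holds for the whole orbit. Then the intersection or the sum of the orbit is a proper non-zero invariant subspace, a contradiction.

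For $\gamma\in\Gamma$ the open sets $U_E$ and $\gamma U_E^{-1}$ meet, so $\gamma$ is a product of two elements of $U_E$. Apply this to a finite generating set.
\end{proof}

\section{Construction of flat projective structures}

\begin{prop}\label{existence}
If $\Gamma$ satisfies {\rm(a)}, then $\Gamma$ is the holonomy group of a flat projective structure on a circle bundle over a closed surface.
\end{prop}
\begin{proof}
Choose $a\in\Gamma$ with a middle gap. Let $\R^4=E^+\oplus E^-$ be its invariant splitting, where $E^+$ belongs to the two larger eigenvalues. Each of the conditions $hE^+\cap E^+=0$ and $hE^+\cap E^-=0$ defines a non-empty Zariski open subset of $\Gamma$. For the first use Lemma \ref{skew}, and for the second take $h=1$. Choose $h$ satisfying both, and put
\[b=hah^{-1},\qquad L^\pm=hE^\pm .\]
By Lemma \ref{skew}, $\Gamma$ has generators $s_1,\dots,s_r$ with $s_iL^-\cap L^-=0$.

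The plane $L^+$ is the graph of an isomorphism $E^+\to E^-$. So we may identify $\R^4$ with $\C^2$ in such a way that $E^+=\C\times0$, $E^-=0\times\C$, and $L^+$ is the diagonal. Put
\[\Omega=S^3\setminus\bigl(S(E^+)\cup S(E^-)\bigr)\cong T^2\times\R .\]
Let $\zeta:\Omega\to\C^*$ be the Hopf map $[z,w]\mapsto z/w$, and let $t=\log|\zeta|$. Writing $u=u^++u^-$ with $u^\pm\in L^\pm$, define complementary solid tori
\[A=\{[u]\mid |u^-|\leq\delta|u^+|\},\qquad A^*=\{[u]\mid |u^-|\geq\delta|u^+|\}.\]
The core of $A$ is the Hopf fibre $\zeta^{-1}(1)$. We take $\delta>0$ so small that $A\subset\{|t|<1\}$.

\smallskip
\emph{Step 1: a closed manifold with $2r$ copies of $A$.}
By the middle gap there is an even $m$ with $t\circ a^m\geq t+3$. The function $t\circ a^m-t$ is bounded. As $a^m$ preserves the orientations of $E^\pm$, it acts trivially on $\pi_1(\Omega)$.

Let $p:\widehat\Omega\to\Omega$ be the covering of degree $2r$ on which a $2r$-th root of $\zeta$ is defined. Then $a^m$ lifts to a diffeomorphism $\hat a$ of $\widehat\Omega$, which generates a free, proper and cocompact action. The quotient $N$ is a closed manifold with a flat projective structure given by $p$. The set $p^{-1}(A)$ consists of $2r$ solid tori
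\[A_1,\dots,A_r,\quad A_1',\dots,A_r',\]
each mapped diffeomorphically onto $A$. They lie over $\{|t|<1\}$, so they embed disjointly in $N$.

\smallskip
\emph{Step 2: the gluing maps.}
As $k\to\infty$, the sets $b^{-k}A^*$ shrink to the circle $S(L^-)$. Since $s_iS(L^-)$ is disjoint from $S(L^-)$, the sets $s_ib^{-k}A^*$ eventually lie in a fixed compact subset of $S^3\setminus S(L^-)$. Large powers of $b$ move this compact set arbitrarily close to $S(L^+)$. Hence we can fix $k$ such that
\[g_i=b^ks_ib^{-k}\quad\text{satisfies}\quad B_i:=g_iA^*\subset\operatorname{int}A\qquad(1\leq i\leq r).\]
Since $b\in\Gamma$, the elements $g_1,\dots,g_r$ still generate $\Gamma$.

Let $B_i'\subset A_i'$ be the lift of $B_i$. Let $X$ be $N$ with the interiors of all $A_i$ and $B_i'$ removed. Form $M$ by gluing $\partial A_i$ to $\partial B_i'$ by $g_i$. The map $g_i$ sends the outer side of $\partial A$ to the inner side of $\partial B_i$. So $g_i\circ p$ on one side of the seam and $p$ on the other side form a diffeomorphism onto a neighbourhood of $\partial B_i$. Thus the projective structure extends to the closed manifold $M$.

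The preimage of $X$ in $\widehat\Omega$ is connected, so $\pi_1(X)$ has holonomy $\langle a^m\rangle$. The group $\pi_1(M)$ is generated by $\pi_1(X)$ and one loop crossing each seam once. For the $i$-th loop take the projection of a path in this preimage from $\partial A_i$ to $\partial B_i'$ through the base point. Its holonomy is $g_i^{\pm1}$. Hence the holonomy group of $M$ is
\[\langle a^m,g_1,\dots,g_r\rangle=\Gamma .\]

\emph{Step 3: the topology of $M$.}
The torus $a^m\{t=-1\}$ is a graph over the torus $\{t=1\}$. So $N$ is the union of $p^{-1}\{|t|\leq1\}$ and a product $T^2\times[0,1]$. As $\hat a$ acts trivially on $\pi_1(\widehat\Omega)$, the lifted Hopf fibration of the first piece extends to a circle fibration of $N$.

Each $B_i$ is a tubular neighbourhood of the great circle $S(g_iL^-)\subset\operatorname{int}A$. The plane $g_iL^-$ is the graph of a linear map $L^+\to L^-$, and scaling this map to zero isotopes the circle within $A$ to the core. Hence $X$ is a circle bundle. On each boundary torus, two of its fibres project to curves in $S^3$ with the linking number $\sigma=\pm1$ of two Hopf fibres.

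On an unknotted torus, two parallel curves of type $(j,l)$ have linking number $jl$, and the equation $jl=\sigma$ determines the slope. Since $g_i$ preserves the orientation of $S^3$, it preserves linking numbers. So it maps fibres to fibres up to isotopy, and $M$ is a circle bundle over a closed, possibly non-orientable, surface.
\end{proof}

\section{Projective structures with Lorentzian holonomy}
Let $M$ be as in Theorem \ref{lorentz}. On $V=\R^{n+1}$ we use the standard Lorentzian form $\ip{\,}{\,}$ and the Euclidean norm $|\ |$. The sphere $S^n$ is the union of two open balls $H_\pm$ of timelike rays, their boundaries, and de Sitter space
\[\dS=\{[v]\mid\ip vv>0\}\cong S^{n-1}\times\R .\]
A \emph{null hyperplane} is a subspace $\xi^\perp$ with $\xi\neq0$ null. For such $\xi$ we put
\[\dS_\xi=\{[v]\in\dS\mid\ip v\xi>0\}.\]
In the affine space $\{\ip v\xi=1\}$ this is the exterior of a paraboloid, so it is diffeomorphic to $\R^n$.

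We equip $\tM$ with the lift of a Riemannian metric of $M$. Bounded subsets of $\tM$ are then relatively compact.

\begin{lem}\label{discs}
There is $\varepsilon_0\in(0,1)$ with the following properties. Let $x\in\tM$ and $D(x)=[v]$.
\begin{enumerate}
\item[\rm(1)] If $\ip vv=1$, there is a null hyperplane $L_x$ such that $\{[v+u]\mid u\in L_x,\ |u|<\varepsilon_0\}$ lifts through $x$ to a set of diameter at most $1$.
\item[\rm(2)] If $\ip vv=-1$, then $\{[v+u]\mid \ip uv=0,\ \ip uu<\varepsilon_0^2\}$ lifts through $x$.
\end{enumerate}
Moreover, each component of $D^{-1}(H_\pm)$ is mapped diffeomorphically onto $H_\pm$.
\end{lem}
\begin{proof}
Let $K\subset\tM$ be a compact set whose translates cover $\tM$. Choose $\varepsilon_0$ so that, for $y\in K$ and $D(y)=[w]$, the ball $\{[w+u]\mid|u|<\varepsilon_0|w|\}$ lifts through $y$ to a set of diameter at most $1$. Choose $\gamma$ with $\gamma x\in K$, and put $g=\rho(\gamma)$. It suffices to check that $|gu|<\varepsilon_0|gv|$ for the vectors $u$ in the statement.

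(1) Write $g=k\,\mathrm{diag}(\lambda,1,\dots,1,\lambda^{-1})\,k'$ with $k,k'\in O(n)\times O(1)$ and $\lambda\geq1$, in a Euclidean orthonormal basis whose first and last vectors are null. This shows that $|gu|\leq|u|$ on a null hyperplane. On the other hand $|gv|^2\geq\ip vv=1$.

(2) If $\ip ww=-1$ and $\ip{u'}w=0$, then $|u'|^2\leq\ip{u'}{u'}|w|^2$, as one sees by writing $w=(\sinh\tau,0,\dots,0,\cosh\tau)$. Apply this to $w=gv$ and $u'=gu$.

By (2), hyperbolic balls of a fixed radius lift. So the hyperbolic metric on $D^{-1}(H_\pm)$ is complete, which gives the last assertion.
\end{proof}

\begin{lem}\label{triangle}
Let $T\subset\dS$ be a closed triangle with vertex $D(x)$. If the two sides at this vertex lift through $x$, then $T$ lifts through $x$.
\end{lem}
\begin{proof}
Choose coordinates on an affine plane $\Pi\supset T$ with $D(x)=0$ and $T=\{\alpha,\beta\geq0,\ \alpha+\beta\leq1\}$. For small $\eta>0$, the triangle $T'=\{\alpha,\beta\geq0,\ \alpha+\beta\leq1+\eta\}$ lies in $\dS$, and the union $J$ of its two sides at $0$ lifts through $x$.

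Regard $\Pi$ as an affine plane in $V$. Its direction meets every hyperplane of $V$ in at least a line. By Lemma \ref{discs}(1) and compactness of $T'$, there is therefore $\varepsilon>0$ such that:
\begin{itemize}
\item[$(*)$] if $D(x')\in T'$, some segment of $\Pi$ with midpoint $D(x')$ and length $2\varepsilon$ lifts through $x'$ to a set of diameter at most $1$.
\end{itemize}
Put $F=\alpha+\beta-\kappa(\alpha^2+\beta^2)$. Take $\kappa>0$ so small that $F$ increases strictly along the rays from $0$ in $T'$, and $F>1$ on the third side of $T'$.

Let $E$ be the open set of all $z\in\Pi$ such that $[0,z]$ lifts through $x$, and let $s:E\to\tM$ be the resulting section. Suppose $T\not\subset E$. Let $z_0$ minimize $F$ on $T'\setminus E$. Then $c=F(z_0)\leq1$, and $R=\{z\in T'\mid F(z)<c\}$ is contained in $E$.

Let $z\in R$ and apply $(*)$ at $s(z)$. Along one half of the segment $F$ is non-increasing, and at its end $F\leq F(z)-\kappa\varepsilon^2$. Follow this half. It cannot reach the third side of $T'$, so it stays in $R$ as long as it has not met $J$. Up to that point its lift is given by $s$. If it does not meet $J$, repeat from its endpoint. Since $F\geq0$ on $T'$, we reach $J$ in at most $1+1/(\kappa\varepsilon^2)$ steps.

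Hence $s(R)$ lies within a bounded distance of $s(J)$, and is relatively compact. But $[0,z_0)\subset R$, so its lift accumulates at a point over $z_0$ and extends to $z_0$. This contradicts $z_0\notin E$.
\end{proof}

Write $x\sim y$ if $x=y$ or if $x,y$ are the ends of a lifted segment of $\dS$.

\begin{cor}\label{convex}
If $x\sim y\sim z$ and $D(x),D(y),D(z)$ lie in a convex subset of $\dS$, then $x\sim z$. If $C\subset\dS$ is open and convex, then $D$ is injective on each component of $D^{-1}(C)$.
\end{cor}
\begin{proof}
For collinear points the first assertion follows from uniqueness of lifts. Otherwise it is Lemma \ref{triangle}. So $\sim$ is an equivalence relation on $D^{-1}(C)$ with open classes, and $D$ is injective on each class.
\end{proof}

For timelike $o$, the great sphere $\Sigma_o=S(o^\perp)$ lies in $\dS$. We call a component of $D^{-1}(\Sigma_o)$ a \emph{slice}.

\begin{lem}\label{slice}
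A slice $P\subset D^{-1}(\Sigma_o)$ is mapped diffeomorphically onto $\Sigma_o$ or onto an open hemisphere of $\Sigma_o$.
\end{lem}
\begin{proof}
Fix $x\in P$. Since $\dim P\geq2$, the set $P'=P\setminus D^{-1}(-D(x))$ is connected. The set $P_x=\{y\in P\mid y\sim x\}$ is open in $P'$. Let $z\in P'$ lie in its closure. Choose $y\in P_x$ so close to $z$ that $y\sim z$, with $D(y)$ off a great circle through $D(x)$ and $D(z)$. The three images lie in an open hemisphere of $\Sigma_o$, so $z\sim x$. Thus $P_x=P'$.

It follows that $D$ is injective on $P$, and that $D(P)$ contains the segment between any two of its non-antipodal points. Let $W\subset o^\perp$ be the open cone over $D(P)$. If $\pm v\in W$, then $2u=(v+u)+(-v+u)\in W$ for all small $u\in o^\perp\setminus\R v$, so $D(P)=\Sigma_o$. Otherwise $W$ is convex and $0\notin W$.

In this case let $v\in\partial W$ with $\ip vv=1$, and let $L\subset o^\perp$ be a supporting hyperplane of $W$ at $v$. Approximate $v$ by unit vectors of $W$ and apply Lemma \ref{discs}(1). In the limit, $\overline W$ contains a neighbourhood of $v$ in some affine hyperplane of $o^\perp$. This neighbourhood lies on one side of $L$, so the hyperplane is $L$. The same argument applies at every non-zero point of $\overline W\cap L$. Hence $\overline W\cap L\setminus\{0\}$ is open and closed in $L\setminus\{0\}$, which is connected because $\dim L=n-1\geq2$. So $L\subset\overline W$, and $W$ is a half-space.
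\end{proof}

\begin{prop}\label{components}
Each component $\cD$ of $D^{-1}(\dS)$ is mapped diffeomorphically onto $\dS$ or onto some $\dS_\xi$.
\end{prop}
\begin{proof}
Call a segment \emph{spacelike} if it lies in some $\Sigma_o$. This is an open condition, and the spacelike directions span each tangent space of $\dS$. So each point of $\dS$ has arbitrarily small neighbourhoods which are parallelepipeds whose segments parallel to the edges are all spacelike. We call these \emph{boxes}. In particular any two points of $\cD$ are joined by a chain of lifted spacelike segments.

Let $x\in\cD$ and $D(x)=[v]$. Since $n\geq3$, any two spheres $\Sigma_o$ through $[v]$ share a great circle through $[v]$. This circle lifts through $x$ if the slice is a sphere, and it does not if the slice is a hemisphere. So all slices through $x$ have the same type. By the chains above, all slices in $\cD$ have the same type. If they are spheres, put $U=\dS$.

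Suppose they are hemispheres. For timelike $o\perp v$, let $\ell_o$ be the linear form on $o^\perp$ with $\ell_o(v)=1$ such that the slice through $x$ has image $\{\ell_o>0\}$. On a $2$-plane containing $v$, this form is determined by the half circle which lifts through $x$. Hence $\ell_o=\ell_{o'}$ on $o^\perp\cap o'^\perp$.

Fix independent timelike $o_1,o_2\perp v$, and let $\ell_x$ be the linear form on $V$ extending $\ell_{o_1}$ and $\ell_{o_2}$. If $o\notin\mathrm{span}(o_1,o_2)$, then
\[o^\perp=(o^\perp\cap o_1^\perp)+(o^\perp\cap o_2^\perp),\]
so $\ell_x$ extends $\ell_o$. Such a vector $o=o_3$ exists because $\dim v^\perp\geq3$. Repeating the argument with the pairs $(o_1,o_3)$ and $(o_2,o_3)$ shows that $\ell_x$ extends every $\ell_o$.

A spacelike segment lies in two different spheres $\Sigma_o$. So if $x$ and $y$ are the ends of its lift, then $\ell_x$ and $\ell_y$ are positively proportional on two hyperplanes containing $v$, and therefore on $V$. Consequently all $\ell_x$, $x\in\cD$, are positive multiples of one form $\ell$, and $\ell>0$ on $D(\cD)$.

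Choose points $x_j$ in one slice with $D(x_j)=[v_j]$, $\ip{v_j}{v_j}=1$ and $v_j\to v_\infty\in\ker\ell$. For a fixed small $\varepsilon>0$, the sets $\{[v_j+u]\mid u\in L_{x_j},\ |u|<\varepsilon\}$ lie in $\dS$, so they lift into $\cD$ and $\ell$ is positive on them. Thus $\ell$ vanishes on a limit of the null hyperplanes $L_{x_j}$. Hence $\ell=\ip\cdot\xi$ with $\xi$ null. Put $U=\dS_\xi$.

In both cases $D(\cD)\subset U$, and a spacelike segment of $U$ lifts through every point of $\cD$ lying over it. So for a box $C\subset U$, every component of $\cD\cap D^{-1}(C)$ is mapped onto $C$. It is mapped injectively by Corollary \ref{convex}. Hence $\cD\to U$ is a covering, and $U$ is simply connected.
\end{proof}

\section{A classification of holonomy groups}

\begin{proof}[Proof of Theorem \ref{lorentz}]
The set $Z=D^{-1}(\partial H_+\cup\partial H_-)$ covers a compact hypersurface of $M$, possibly empty. Each component of $Z$ has a component of $D^{-1}(H_\pm)$ on one side and a component of $D^{-1}(\dS)$ on the other. The stabilizer in $\pi_1(M)$ of a component of $Z$, or of the closure of a component of $\tM\setminus Z$, acts cocompactly on it.

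By \S4, $D$ is injective on each component of $\tM\setminus Z$. It is also injective on the closure of such a component. Indeed, two boundary points with the same image have the same small half-neighbourhoods in the component, so they coincide.

If $D^{-1}(\dS)$ is empty, then $M$ is hyperbolic by Lemma \ref{discs}. Otherwise let $\cD$ be a component of it.

\smallskip
\emph{Case 1: $D(\cD)=\dS$.} We use the argument of Calabi and Markus \cite{calabi-markus}. The compact set $\Sigma_o$ meets all its translates, so the stabilizer of $\cD$ is finite. Hence $\overline\cD$ is compact and is mapped bijectively onto $\overline\dS$. Each of its two boundary spheres is the whole boundary of the adjacent copy of $H_\pm$. So $D:\tM\to S^n$ is a diffeomorphism. The finite holonomy group preserves a timelike line and acts freely on $S^n$. Hence it is $\{1\}$ or $\{\pm1\}$.

\smallskip
\emph{Case 2: $D(\cD)=\dS_\xi$.} The stabilizer of $\cD$ preserves the ray $[\xi]$. On $\{\ip vv=1\}$ put $\tau=\log\ip v\xi$. The de Sitter metric on $\dS_\xi$ is $-d\tau^2+e^{2\tau}|dy|^2$, with $y\in\R^{n-1}$. The vector field $\partial_\tau=-\operatorname{grad}\tau$ is invariant and has divergence $n-1$. This is impossible on a closed manifold, so $\cD\neq\tM$.

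Let $Z_0\subset\partial\cD$ be a component of $Z$. Its image avoids $[\pm\xi]$, because every neighbourhood of these points meets $\dS\cap S(\xi^\perp)$. So $D(Z_0)$ lies in the paraboloid
\[\mathcal P=\{v\mid\ip vv=0,\ \ip v\xi=1\}\cong\R^{n-1},\]
on which the stabilizer of $[\xi]$ acts by similarities. Thus $Z_0$ covers a closed similarity manifold. By Fried's theorem, $D(Z_0)$ is $\mathcal P$ or the complement of a point $\eta\in\mathcal P$.

Let $\cH$ be the component of $\tM\setminus Z$ on the other side of $Z_0$. The image $D(Z_0)$ is dense in $\partial D(\cH)$, and $D$ is injective on $\overline\cD$ and on $\overline\cH$. Hence $Z_0$ is the whole boundary of both. So $\tM=\cD\cup Z_0\cup\cH$, and $D$ identifies $\tM$ with the affine space $\mathbb A=\{\ip v\xi=1\}$ or with $\mathbb A\setminus\{\eta\}$.

In the first situation $\pi_1(M)$ acts freely on $\mathcal P$, hence by isometries, and so it fixes the vector $\xi$. The unbounded function $\ip vv$ on $\mathbb A$ then descends to $M$, which is absurd.

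In the second, write points of $\mathbb A$ as $\eta+y+z\xi$ with $y\perp\xi,\eta$. The holonomy preserves $[\xi]$ and $[\eta]$, so it acts by maps $(y,z)\mapsto(\lambda Ry,\lambda^2z)$. Such a map with $\lambda=1$ fixes the $z$-axis, so it is trivial by freeness. Hence $\lambda$ embeds $\pi_1(M)$ in $\R_{>0}$. The image is discrete by properness and non-trivial by compactness, so it is infinite cyclic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Case (a) is realized by Proposition \ref{existence}, and case (b) by the Klein model. Conversely, suppose that $\Gamma$ is the holonomy group of a closed $3$-manifold $M$ and that (a) fails.

If $\Gamma$ preserved a definite form, then $M$ would have a metric of constant positive curvature. So $\Gamma$ would be finite, hence trivial by Zariski connectedness, contrary to irreducibility. Thus $\Gamma$ preserves a Lorentzian form and Theorem \ref{lorentz} applies. In its list only the hyperbolic manifolds have irreducible holonomy. This gives (b) and the uniqueness of $M$.
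\end{proof}

\section{Examples}
\noindent{\bf Zariski dense groups.}
Every finitely generated Zariski dense subgroup of $SL(4,\R)$ or $Sp(4,\R)$ satisfies (a). This includes all their lattices, and dense groups such as $SL(4,\Z[1/2])$. In particular the holonomy group of a closed $3$-manifold can be infinite and have Kazhdan's property (T).

\medskip\noindent{\bf Two representations of one group.}
Let $\Gamma$ be a finitely generated subgroup of $SL(2,\C)$, Zariski dense over $\R$. Acting on $\C^2=\R^4$, it is always the holonomy group of a closed $3$-manifold. Its image acting on Hermitian $2\times2$ matrices is one only when that image is a torsion-free cocompact lattice.

\medskip\noindent{\bf Castling transforms.}
Let $M$ be given by Theorem \ref{main} for a dense subgroup of $SL(4,\R)$. Its castling transforms \cite{hkato} are principal bundles over $M$ with groups $PGL(3,\R)$, $PGL(3,\R)\times PGL(11,\R)$, and so on. They carry right invariant flat projective structures whose coordinate changes are those of $M$ or their contragredients. Dividing by torsion-free cocompact lattices of the structure groups gives closed projectively flat manifolds with non-discrete holonomy in dimensions $11,131,\dots$.

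\begin{thebibliography}{99}
\small
\bibitem{benoist-cone} Y.~Benoist, Propri\'et\'es asymptotiques des groupes lin\'eaires, Geom. Funct. Anal. 7 (1997), 1--47.
\bibitem{benoist-tores} Y.~Benoist, Tores affines, Contemp. Math. 262 (2000), 1--37.
\bibitem{calabi-markus} E.~Calabi and L.~Markus, Relativistic space forms, Ann. of Math. 75 (1962), 63--76.
\bibitem{carriere} Y.~Carri\`ere, Autour de la conjecture de L.~Markus sur les vari\'et\'es affines, Invent. Math. 95 (1989), 615--628.
\bibitem{choi} S.~Choi, $\R P^n\#\R P^n$ and some others admit no real projective structure, arXiv:2209.02924.
\bibitem{choi-goldman} S.~Choi and W.~Goldman, The classification of real projective structures on compact surfaces, Bull. Amer. Math. Soc. 34 (1997), 161--171.
\bibitem{cooper-goldman} D.~Cooper and W.~Goldman, A $3$-manifold with no real projective structure, arXiv:1207.2007.
\bibitem{fried} D.~Fried, Closed similarity manifolds, Comment. Math. Helv. 55 (1980), 576--582.
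\bibitem{gkm} D.~Gallo, M.~Kapovich and A.~Marden, The monodromy groups of Schwarzian equations on closed Riemann surfaces, Ann. of Math. 151 (2000), 625--704.
\bibitem{goldman} W.~Goldman, Projective structures with Fuchsian holonomy, J. Differential Geom. 25 (1987), 297--326.
\bibitem{gw1} O.~Guichard and A.~Wienhard, Convex foliated projective structures and the Hitchin component for $PSL_4(\R)$, Duke Math. J. 144 (2008), 381--445.
\bibitem{gw2} O.~Guichard and A.~Wienhard, Anosov representations: domains of discontinuity and applications, Invent. Math. 190 (2012), 357--438.
\bibitem{hkato} H.~Kato, Castling transformations of projective structures, arXiv preprint, 2013.
\bibitem{makato} Ma.~Kato, On compact complex $3$-folds with lines, Japan. J. Math. 11 (1985), 1--58.
\bibitem{klingler} B.~Klingler, Compl\'etude des vari\'et\'es lorentziennes \`a courbure constante, Math. Ann. 306 (1996), 353--370.
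\bibitem{mess} G.~Mess, Lorentz spacetimes of constant curvature, Geom. Dedicata 126 (2007), 3--45.
\bibitem{nori} M.~Nori, The Schottky groups in higher dimensions, Contemp. Math. 58 (1986), 195--197.
\bibitem{scannell} K.~Scannell, Flat conformal structures and the classification of de Sitter manifolds, Comm. Anal. Geom. 7 (1999), 325--345.
\end{thebibliography}
\end{document}
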